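\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{itheo}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\HH}{\mathbf H}
\newcommand{\burn}[2]{\mathbf B_{#1}(#2)}
\newcommand{\gro}[3]{\langle #1,#2\rangle_{#3}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Bounded cohomology of free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that free Burnside groups of large odd exponent have non-zero real bounded cohomology in degree three. We also show that the simplicial volume of a closed hyperbolic manifold of dimension at least three survives, almost entirely, in the periodic quotients of its fundamental group.
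\end{abstract}

\tableofcontents

\section*{Introduction}

Given a group $G$, we write $G^n$ for the subgroup generated by its $n$-th powers. The largest group of exponent $n$ with $r$ generators is the free Burnside group $\burn rn=\mathbf F_r/\mathbf F_r^n$. Answering a question of W.~Burnside \cite{Bur02}, P.S.~Novikov and S.I.~Adian showed in 1968 that it is infinite when $r\geq2$ and $n$ is odd and large \cite{NA68}. S.I.~Adian later proved that it is not amenable \cite{Adi82}. More generally, if $G$ is a non-cyclic torsion-free hyperbolic group, then $G/G^n$ is infinite for large odd $n$. This is due to A.Y.~Ol'shanski\u\i\ \cite{Ols91}, and a geometric proof was found by T.~Delzant and M.~Gromov \cite{DG08}.

These groups are limits of hyperbolic groups, and bounded cohomology offers a way to measure how much negative curvature is left in the limit. We consider two questions. Does $\burn rn$ carry a non-zero real bounded class of positive degree? If $G$ is the fundamental group of a closed hyperbolic manifold, does the fundamental class keep a positive $\ell^1$-seminorm in $G/G^n$?

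In degree two both answers are negative. D.~Calegari proved that stable commutator length vanishes in any group satisfying a law \cite{Cal10}, and it follows that the second real bounded cohomology of such a group is zero (see E.~Bogliolo \cite[\S7]{Bog25}). In degree three, T.~Yoshida and T.~Soma used hyperbolic volume to produce many classes on surface groups and free groups \cite{Yos87,Som97}. R.~Frigerio, M.B.~Pozzetti and A.~Sisto extended them to all acylindrically hyperbolic groups \cite{FPS15}. Their method starts from a free subgroup, so it does not apply to periodic groups. Our first theorem answers the first question.

\begin{itheo}[see Th.~\ref{burnside}]
There exists $n_0$ such that for every odd $n\geq n_0$, the space $H^3_b(\burn rn;\R)$ is non-zero if $r\geq2$, and has the dimension of the continuum if $r\geq4$. The same holds modulo the classes of seminorm zero.
\end{itheo}

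The second one answers the second question, with the optimal constant. We denote by $\|M\|$ the simplicial volume of $M$.

\begin{itheo}[see Th.~\ref{volume}]
Let $M$ be a closed oriented hyperbolic manifold of dimension $d\geq3$, with fundamental group $G$. Let $[M]_n$ be the image of its fundamental class in $H_d(G/G^n;\R)$. Then $\|[M]_n\|_1$ tends to $\|M\|$ as $n$ tends to infinity through odd values.
\end{itheo}

For surfaces, by contrast, the seminorm of $[M]_n$ is zero for every $n$.

The group $G/G^n$ is a direct limit of hyperbolic groups $G_k$, each one a small cancellation quotient of the previous one. In a given $G_k$, non-zero homology classes of degree at least two have positive seminorm, by a theorem of I.~Mineyev \cite{Min01}. A related result for a single Dehn filling was proved by K.~Fujiwara and J.F.~Manning \cite{FM11}. The difficulty is that there are infinitely many steps. We cannot afford to lose a fixed factor at each of them, however close to $1$ it may be.

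We therefore carry along the sequence a cocycle together with a \emph{centre} for each triangle, which is a probability measure. We require that a simplex can have almost maximal volume only if the centres of its triangles almost coincide. At each step the cocycle is modified near the new relations, and the centres decide how. The error made on a simplex is then proportional to the disagreement between its centres, so it is absorbed by the volume that this simplex was lacking. The rescaling that precedes the next step restores the margin. Thus the bound on the cocycle never increases.

To obtain infinitely many classes we need cocycles that are only invariant under a normal subgroup $H$ of $G$. We use for this purpose R.~Coulon's version of the Delzant--Gromov construction, in which only powers of elements of $H$ are killed \cite{Cou13}. Fix a point $o$ of the hyperbolic space $\HH^d$, and let $V_d$ be the supremum of the volumes of geodesic simplices. If $f$ is a bounded measurable function on $\HH^d$, let $\vol_f(g_0,\dots,g_d)$ be its integral over the oriented geodesic simplex with vertices $g_0o,\dots,g_do$.

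\begin{itheo}[Main Theorem]\label{main}
Let $G$ be the fundamental group of a closed oriented hyperbolic manifold of dimension $d\geq3$. Let $H$ be a non-trivial finitely generated normal subgroup such that $G/H$ is torsion-free, and let $\epsilon,R>0$. For every sufficiently large odd $n$ there is a linear map $f\mapsto c_f$, from $H$-invariant bounded measurable functions on $\HH^d$ to $H/H^n$-invariant homogeneous cocycles $(G/H^n)^{d+1}\to\R$, such that
\begin{enumerate}
\item[(i)] $\|c_f\|_\infty\leq(1+\epsilon)V_d\|f\|_\infty$,
\item[(ii)] $c_f(g_0H^n,\dots,g_dH^n)=\vol_f(g_0,\dots,g_d)$ whenever $\{g_0o,\dots,g_do\}$ has diameter at most $R$.
\end{enumerate}
\end{itheo}

We do not treat even exponents, nor the bounded cohomology of $\burn rn$ itself in degrees larger than three.

\paragraph{Outline of the paper.} Section~\ref{sec:app} derives the first two theorems from the main one. In Section~\ref{sec:sc} we recall what we need from small cancellation theory, introduce centred cocycles and push them through one quotient. The result is an induction lemma (Lemma~\ref{induction}), which is iterated in Section~\ref{sec:proof}.

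\section{Bounded classes on Burnside groups}\label{sec:app}

All coefficients are real. If a group acts freely on a set, its bounded cohomology is computed isometrically by the bounded invariant homogeneous cochains on that set. Homomorphisms do not increase seminorms. Restriction is isometric for a subgroup of finite index, and for a normal subgroup with amenable quotient. We refer to \cite{Fri17} and \cite[\S8.6]{Mon01} for these facts.

Let $M$ and $G$ be as in the introduction. We fix a finite linear combination $z$ of elements of $G^{d+1}$ which is a cycle modulo $G$ and represents $[M]$. In this section the main theorem is applied with $R$ so large that (ii) holds for the simplices of $z$, and hence for their translates.

\subsection{Simplicial volume in periodic quotients}

\begin{theo}\label{volume}
If $d\geq3$, then $\|[M]_n\|_1$ tends to $\|M\|$ as $n$ tends to infinity through odd values.
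\end{theo}

\begin{proof}
Apply the main theorem with $H=G$ and $f=1$. The cocycle $c_1$ takes the value $\vol(M)$ on $[M]_n$. By the theorem of Gromov and Thurston, $\|M\|=\vol(M)/V_d$ \cite{Gro82}. Hence $\|M\|/(1+\epsilon)\leq\|[M]_n\|_1\leq\|M\|$ for all large odd $n$.
\end{proof}

\subsection{Free Burnside groups}

Suppose that $M$ is a $3$-manifold which fibres over the circle. Let $H$ be the fundamental group of the fibre, and let $h\colon\HH^3\to\R$ lift the fibration. Choose $t\in G$ with $h\circ t=h+1$. To $u\in\ell^\infty(\Z)$ we associate the $H$-invariant function $f=u(\lfloor h\rfloor)$. Let $\alpha(u)\in H^3_b(H/H^n)$ be the class of $c_f$.

\begin{lemm}\label{folner}
The pull-back of $\alpha(u)$ to $H$ has seminorm at least
\[
\frac{\vol(M)}{\|z\|_1}\ \limsup_{N\to\infty}\frac1N\Big|\sum_{i=0}^{N-1}u(i)\Big|.
\]
\end{lemm}

\begin{proof}
This is the usual F\o lner argument (compare \cite{Yos87,Som97}). Put $z_N=\sum_{i=0}^{N-1}t^iz$. The boundary of $z$ is a finite combination of chains $g\tau-\tau$. Modulo $H$ the boundary of $z_N$ therefore telescopes, and its norm is bounded independently of $N$. The straightening of $z_N$ in $\HH^3/H$ has bounded multiplicity. Outside a set of bounded volume, its algebraic multiplicity is the indicator function of $\{0\leq h<N\}$. By (ii), $c_f(z_N)$ differs from $\vol(M)\sum_{i<N}u(i)$ by a bounded amount. This remains true if we add to $c_f$ the coboundary of a bounded $H$-invariant cochain. Since $\|z_N\|_1\leq N\|z\|_1$, the lemma follows.
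\end{proof}

\begin{theo}\label{burnside}
There exists $n_0$ such that for every odd $n\geq n_0$ the following holds. If $r\geq2$, then $H^3_b(\burn rn)$ contains a class of positive seminorm. If $r\geq4$, it contains a subspace of dimension $2^{\aleph_0}$ on which the seminorm is a norm.
\end{theo}

\begin{proof}
Assume first that $r\geq4$. By Thurston's theorem there is a closed hyperbolic $3$-manifold which fibres with fibre of genus two \cite{Ota96}. Choose an epimorphism $\mathbf F_r\to H$. The group $H'=[H,H]$ is free, so its inclusion in $H$ lifts to $\mathbf F_r$. Hence the natural map $H'\to H/H^n$ factors as
\[
H'\longrightarrow\burn rn\longrightarrow H/H^n.
\]
Restriction from $H$ to $H'$ is isometric. The bound of Lemma~\ref{folner} thus holds for the pull-back of $\alpha(u)$ to $\burn rn$. For $a>0$ let $u_a(i)=\cos(a\log(1+|i|))$. Its $N$-th Ces\`aro mean is $(1+a^2)^{-1/2}\cos(a\log N-\arctan a)+o(1)$. So the bound is positive for every non-trivial linear combination of the $u_a$.

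Now let $r\geq2$. Take a closed oriented hyperbolic $3$-manifold whose group $G$ has two generators, for instance the Weeks manifold. By the proof of Theorem~\ref{volume}, some class of $H^3_b(G/G^n)$ has a pull-back to $G$ of positive seminorm. By a theorem of I.~Agol, a finite cover of the manifold fibres \cite{Ago13}. Let $H'$ be the commutator subgroup of the fibre group. It is free, and restriction from $G$ to $H'$ is isometric. As before $H'\to G/G^n$ factors through $\burn rn$, which gives the result.
\end{proof}

Since $\burn rn$ is countable, the dimension cannot exceed $2^{\aleph_0}$.

\section{Small cancellation theory}\label{sec:sc}

The integer $d\geq3$ is fixed. The letter $C$, the notation $O(\cdot)$ and the symbol $\asymp$ involve constants which only depend on $d$ and on the universal constant $\delta_1$ below. Two parameters will appear. The radius $\rho$ is large compared with all these constants, and the rescaling factor $L$ is large compared with $\rho$.

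\subsection{Hyperbolic spaces}

We write $|x-y|$ for the distance and $\gro xyv=\frac12(|x-v|+|y-v|-|x-y|)$ for the Gromov product. We freely use tree approximation, projections on quasi-convex sets and the stability of local quasi-geodesics \cite{CDP90}.

A \emph{triangle}, a \emph{face} and a \emph{simplex} are tuples with respectively $3$, $d$ and $d+1$ entries. All our tuples have at most $d+2$ entries. The \emph{hull} of a tuple is the union of geodesics joining its entries. A triangle $(x,y,z)$ has three \emph{internal points}; the one on $[y,z]$ is at distance $\gro xzy$ from $y$. We call any of them the \emph{middle} of the triangle. In a tree it is the median. If $\zeta$ is the middle, then $|v-\zeta|$ is, up to $O(1)$, the largest Gromov product at $v$ of two entries.

We put
\[
w(x,x';y,z)=\tfrac12\Big(\min\big\{|x-y|+|x'-z|,\ |x-z|+|x'-y|\big\}-|x-x'|-|y-z|\Big)_+.
\]
Up to a multiple of the hyperbolicity constant, this is the distance between $[x,x']$ and $[y,z]$. The \emph{neck} of a simplex $\sigma$ is
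\[
\ell(\sigma)=\max_{\sigma=\sigma_1\sqcup\sigma_2}\ \min_{x,x'\in\sigma_1,\ y,z\in\sigma_2}w(x,x';y,z),
\]
where each part has at least two entries. In a tree, the minimum is the distance between the hulls of $\sigma_1$ and $\sigma_2$, and the medians of $\sigma$ form a set of diameter at most $d\,\ell(\sigma)$. Moreover $w$ and $\ell$ vary by $O(1)$ when all medians move by $O(1)$.

Let $v$ be a point of a proper geodesic $\delta_1$-hyperbolic space. Let $\theta_v(x,y)$ be the infimum of the integrals of $e^{-\kappa|v-\,\cdot\,|}$ along paths from $x$ to $y$. By M.~Bonk, J.~Heinonen and P.~Koskela \cite[Chap.~4]{BHK01}, we can fix $\kappa>0$, depending only on $\delta_1$, so that the metric $\theta_v$ satisfies
\begin{equation}\label{bhk}
\theta_v(x,y)\asymp e^{-\kappa\gro xyv}\min\{1,|x-y|\}.
\end{equation}

\subsection{The approximating sequence}

The next statement gathers the results that we borrow. The construction is due to T.~Delzant and M.~Gromov \cite{DG08}. For normal subgroups it is given by the induction lemma of \cite{Cou13} and the proof of the main theorem there. The metric properties are proved in \cite[\S\S3--6]{Cou14}. See also \cite[Th.~5.1, Prop.~6.1 and Th.~6.9]{Cou16}, where it is pointed out that the radius can be taken arbitrarily large.

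\begin{theo}\label{sequence}
There is a universal constant $\delta_1$ such that the following holds for every sufficiently large $\rho$. Let $G$ and $H$ be as in the main theorem. Let $X_0$ be $\HH^d$ with its metric multiplied by a sufficiently small $a>0$. There are $\Delta>0$ and numbers $L=L_n$ tending to infinity such that, for every large odd $n$, there are epimorphisms
\[
G=G_0\to G_1\to G_2\to\cdots
\]
with direct limit $G/H^n$, and proper cocompact isometric actions of $G_k$ on proper geodesic $\delta_1$-hyperbolic spaces $X_k$, related as follows.

Let $X=\frac1LX_k$. There is a $G_k$-invariant family $(Y_v)_{v\in\mathcal V}$ of subsets of $X$. Each $Y_v$ has infinite cyclic stabilizer and lies at Hausdorff distance at most $\Delta/L$ from a geodesic line. For $u\neq v$, the projection of $Y_v$ on $Y_u$ has diameter at most $\Delta/L$. The length space $\dot X$ is obtained by attaching along each $Y_v$ a cone of radius $\rho$ with apex $v$. Then $X_{k+1}=\dot X/K$, where $K$ is the kernel of $G_k\to G_{k+1}$. Moreover:
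\begin{enumerate}
\item[(i)] $\dot X$ is $\delta_1$-hyperbolic, and $|v-x|_{\dot X}=\rho+d_{\dot X}(x,Y_v)$ for $x\in X$.
\item[(ii)] There is a non-decreasing $1$-Lipschitz function $\mu$, with $\mu(1)\geq\frac12$, such that $\mu(|x-x'|_X)\leq|x-x'|_{\dot X}\leq|x-x'|_X$ for $x,x'\in X$. If $x,x'\in Y_v$, then $|x-x'|_{\dot X}\leq\mu(|x-x'|_X)+1$.
\item[(iii)] If $x\in\dot X$ is at distance at least $\rho/10$ from $\mathcal V$, then its stabilizer in $K$ is trivial and the ball $B(x,\rho/100)$ is mapped isometrically onto the corresponding ball of $X_{k+1}$.
\end{enumerate}
\end{theo}

Until the end of Section~\ref{sec:sc} we fix $k$ and write $\bar X=X_{k+1}$. The image $H_k$ of $H$ in $G_k$ contains $K$. In $\dot X$ as well as in $\bar X$, distinct apices are at least $2\rho$ apart, and at least $\rho$ away from the image of $X$. We assume that $\delta_1/L$ and $\Delta/L$ are at most $1/\rho$. By a geodesic of $\dot X$ we mean a path whose length exceeds the distance between its ends by at most $1$.

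\begin{lemm}\label{compare}
Let $x,y,p\in X$, with $p$ at distance at most $1$ from a geodesic $[x,y]$ of $X$. Then, in $\dot X$,
\begin{enumerate}
\item[(i)] $p$ is at distance $O(\rho)$ from any geodesic joining $x$ to $y$,
\item[(ii)] $\gro pxu\geq\min\{\gro xyu,\rho\}-O(1)$ for every apex $u$.
\end{enumerate}
\end{lemm}

\begin{proof}
Consider a geodesic of $\dot X$ with ends in $X$, made of finitely many paths each lying in $X$ or in a cone. Subdivide it by points $x_0,\dots,x_N$ of $X$, so that two consecutive ones are either $1$-close in $X$ or lie in the base of a cone visited by the path. Take $N$ minimal. Then $|x_i-x_{i+2}|_X>1$, so $|x_i-x_j|_{\dot X}\geq|i-j|/4-2$. The geodesic $[x_i,x_{i+1}]$ of $X$ has diameter at most $2\rho+2$ in $\dot X$. Hence for $q\in X$, the Gromov products in $X$ satisfy
\begin{equation}\label{chain}
\gro{x_i}{x_{i+1}}q^X\geq|q-x_i|_{\dot X}-3\rho,
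\qquad
\gro{x_j}{x_N}q^X\geq\min_{i\geq j}\Big\{\gro{x_i}{x_{i+1}}q^X-\frac{i-j+1}\rho\Big\}.
\end{equation}
The second inequality is the hyperbolicity of $X$, applied repeatedly.

(i) Take $x_0=x$ and $x_N=y$. Let $x_j$ be closest to $p$ in $\dot X$, at distance $r$. Then
\[
|p-x_i|_{\dot X}\geq\max\{r,\ |i-j|/4-2-r\}\geq r/2+|i-j|/16-1.
\]
Applying (\ref{chain}) on both sides of $x_j$ gives $1\geq\gro xyp^X\geq r/2-3\rho-2$.

(ii) Write $q_x$ for a projection of $x$ on $Y_u$ in $X$. Take a geodesic from $u$ to $x$, let $x_0$ be its last point in the cone of $u$, and subdivide the rest as above, without using $Y_u$. Then $d_{\dot X}(x_i,Y_u)\geq i/4-2$. We claim that $|x_0-q_x|_X=O(1)$. Only $O(1)$ steps start within distance $3$ of $Y_u$, and each of them moves the projection by $O(1)$. Any other step moves it by $O(1/\rho)$. So the first $j=\lceil100\rho\rceil$ steps move it by $O(1)$. If $N>j$, then (\ref{chain}) with $q=q_{x_j}$ gives $\gro{x_j}xq^X\geq\rho$, and $q_x$ is $O(1)$-close to $q$. This proves the claim.

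Thus $\gro x{q_x}u\geq\rho-O(1)$ for every $x\in X$. Consequently
\[
\min\{\gro xyu,\rho\}=\gro{q_x}{q_y}u+O(1)=\rho-\tfrac12\mu(|q_x-q_y|_X)+O(1).
\]
The same formula holds for $p$ and $x$, and $|q_p-q_x|_X\leq|q_x-q_y|_X+O(1)$.
\end{proof}

\subsection{Centred cocycles}

Given two probability measures on a metric space, let $W$ be the infimum of $\mathbb E\min\{1,|p-p'|\}$ over their couplings $(p,p')$. This distance is convex and at most $1$. If $m$ assigns a probability measure to each triangle, the \emph{spread} $\Sp(\sigma)$ of a simplex is the maximum of $W(m(\tau),m(\tau'))$ over its triangles $\tau,\tau'$.

\begin{defi}
Let $\Omega$ be a $G_k$-orbit in $X_k$. A \emph{$\Lambda$-centred cocycle} on $\Omega$ is a pair $(c,m)$. Here $c\colon\Omega^{d+1}\to\R$ is an alternating $H_k$-invariant cocycle, $m$ is a symmetric $H_k$-equivariant map from $\Omega^3$ to the probability measures on $X_k$, and
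\begin{enumerate}
\item[(C1)] $m(\tau)$ is supported within distance $\Lambda$ of the middle of $\tau$,
\item[(C2)] $W(m(x,y,z),m(x',y,z))\leq\Lambda e^{-w(x,x';y,z)/\Lambda}$,
\item[(C3)] $|c(\sigma)|\leq\Lambda e^{-\ell(\sigma)/\Lambda}$,
\item[(C4)] $|c(\sigma)|+\frac14\Sp(\sigma)\leq1$.
\end{enumerate}
\end{defi}

From now on $(c,m)$ is a $\Lambda$-centred cocycle on a $2\rho$-dense orbit $\Omega$, and $L$ is also large compared with $\Lambda$. The constants $C$ and $O(\cdot)$ will not depend on $\Lambda$. The first observation is that rescaling improves (C4).

\begin{lemm}\label{rescale}
For the metric of $X$, we have $|c(\sigma)|+\frac12\Sp(\sigma)\leq1$.
\end{lemm}

\begin{proof}
If the neck of $\sigma$ in $X_k$ is at least $\Lambda\log(2\Lambda)$, then $|c(\sigma)|\leq\frac12$. Otherwise the supports of the $m(\tau)$, for $\tau\subset\sigma$, lie in a subset of $X_k$ whose diameter is bounded in terms of $\Lambda$. On this subset, dividing the metric by $L$ divides $\min\{1,|p-p'|\}$ by at least $2$.
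\end{proof}

Let $\bar\Omega$ be the image of $\Omega$ in $\bar X$. We consider tuples whose entries are points of $\bar\Omega$ or apices of $\bar X$, with no apex repeated. Such a tuple is \emph{short} if $\gro xyu\geq\rho/5$ for every apex $u$ and all entries $x,y$ other than $u$.

\begin{prop}\label{start}
There are an invariant alternating function $c_0$ on short simplices, satisfying the cocycle relation on short tuples, and an equivariant symmetric map $m_0$ from short triangles to probability measures on $\bar X$, with the following properties. On short tuples,
\begin{gather}
W(m_0(x,y,z),m_0(x',y,z))\leq Ce^{-w(x,x';y,z)/\rho},\label{E1}\\
|c_0(\sigma)|\leq Ce^{-\ell(\sigma)/\rho},\qquad |c_0(\sigma)|+\tfrac12\Sp_0(\sigma)\leq1,\label{E2}
\end{gather}
where $\Sp_0$ is the spread for $m_0$. If $\tau$ has middle $\zeta$ and $p\in\supp m_0(\tau)$, then $p$ lies in the image of $X$, $|p-\zeta|=O(\rho)$, and for every apex $u$,
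\begin{equation}\label{E3}
\gro p\zeta u\geq\min\{|u-\zeta|,\rho/2\}-O(1).
\end{equation}
\end{prop}

\begin{proof}
\emph{Extension to the apices of $\dot X$.} Choose equivariantly an end $\xi_v\in\partial X$ of each $Y_v$. This is possible because the stabilizer of $Y_v$ is infinite cyclic. These ends are distinct. Approximate $\xi_v$ by points of $\Omega$ at distance at most $1$ from $Y_v$, and define $c$ and $m$ on tuples of $\Omega\cup\mathcal V$ by passing to the limit. The limits exist and do not depend on the choices. For $m$ this follows from (C2). For $c$, changing an entry $x$ into $x'$ adds the values of $c$ on $d$ simplices containing $x$, $x'$ and $d-1\geq2$ other entries, and (C3) applies.

The approximating points are at distance at most $\rho+1$ from $v$ in $\dot X$. By Lemma~\ref{compare}(i), the value of $w$ in $\dot X$ exceeds its value in $X$ by at most $O(\rho)$. Therefore, if $\ell$ is the neck in $\dot X$,
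\[
|c(\sigma)|\leq\min\big\{1,\ \Lambda e^{-L(\ell-O(\rho))/\Lambda}\big\}\leq Ce^{-\ell/\rho}.
\]
The same argument gives (\ref{E1}) in $\dot X$. Lemma~\ref{rescale} passes to the limit.

By (C1), the measure of an approximating triangle is supported within distance $1$ of its three sides in $X$. Let $p\in\supp m(\tau)$. Lemma~\ref{compare}(i) gives $|p-\zeta|=O(\rho)$ in $\dot X$. An apex $v\neq u$ and its approximating points have Gromov product at least $\rho-1$ at $u$. So Lemma~\ref{compare}(ii) holds for any two entries $x,y\neq u$ of $\tau$. Choose them with $\gro xyu=|u-\zeta|+O(1)$. As $\gro x\zeta u\geq\gro xyu-O(1)$, we obtain (\ref{E3}) in $\dot X$.

\emph{Lifting short tuples.} Let $\sigma$ be short. Let $Y$ be its hull, from which we remove the open balls of radius $\rho/6$ around those entries that are apices. This set stays at distance at least $\rho/6$ from all apices. It is $O(1)$-quasi-convex, since the geodesics issuing from an apex of $\sigma$ fellow travel for a time $\rho/5$. Let $U$ be a connected $O(1)$-neighbourhood of $Y$. Every loop of $U$ decomposes into loops of length $O(1)$ lying $O(1)$-close to $Y$. By Theorem~\ref{sequence}(iii), $U$ lifts to $\dot X$, uniquely up to $K$. The geodesics issuing from an apex of $\sigma$ enter $Y$ at $O(1)$-close points, so their lifts issue from a common apex.

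We obtain a lift of $\sigma$, well defined up to $K$ and compatible with taking subtuples. It has the same mutual distances as $\sigma$, because geodesics lift to paths of the same length and $\dot X\to\bar X$ is $1$-Lipschitz. We define $c_0$ as the value of $c$ on the lift, and $m_0$ as the image in $\bar X$ of the measure of the lift. Everything but (\ref{E3}) follows at once.

The middle of a short triangle is at distance at least $\rho/5-O(1)$ from all apices, and it lifts to a middle of the lifted triangle. By (\ref{E3}) in $\dot X$, a geodesic from $p$ to this lift stays at distance at least $\rho/6$ from the apices. Its image is a local quasi-geodesic, hence is $O(1)$-close to a geodesic of $\bar X$. This image avoids the ball of radius $\min\{|u-\zeta|,\rho/2\}-O(1)$ around each apex $u$, which proves (\ref{E3}).
\end{proof}

\subsection{Crossing the apices}\label{sec:cross}

We now work in $\bar X$ and extend $(c_0,m_0)$ to all tuples of $\bar\Omega$, one apex at a time.

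Given a tuple $\sigma$, let $\sigma^*$ be the smallest set containing its entries and every apex $u$ such that $\gro xyu\leq2\rho/5$ for some $x,y\in\sigma^*$.

\begin{lemm}\label{closure}
The set $\sigma^*$ lies in the $\rho/2$-neighbourhood of the hull of $\sigma$, and is finite. If $v$ is an apex and $y\in\sigma^*\setminus\{v\}$, then $\gro xyv\geq\rho/2$ for some entry $x\neq v$ of $\sigma$.
\end{lemm}

\begin{proof}
Let $x,y$ be entries, or apices in this neighbourhood, and let $x',y'$ be their projections on the hull. If $u\neq x,y$ is an apex, then $\gro x{x'}u$ and $\gro y{y'}u$ are at least $\rho$. So $\gro xyu\leq2\rho/5$ forces $\gro{x'}{y'}u\leq2\rho/5+O(1)$, and $u$ is in the neighbourhood too. Finiteness follows from the properness of $\bar X$.

The last assertion is clear if $y$ is an entry. Otherwise $y'$ lies on a geodesic between two entries $x_1,x_2$, and $\gro{x_1}{y'}v+\gro{x_2}{y'}v\geq|y'-v|\geq3\rho/2$. One of $x_1,x_2$ is thus suitable.
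\end{proof}

Fix a tuple $S$ of $\bar\Omega$ and an enumeration $v_1,\dots,v_N$ of the apices in $S^*$. Their projections on the hull of $S$ are at least $\rho$ apart. Approximate this hull by a tree, and attach to it a segment of length at most $\rho/2$ for each apex. This identifies $S^*$ with a subset of a tree $T$, up to an additive error $O(1)$ on distances. A ball of radius $r$ in $T$ contains $O(1+r/\rho)$ apices. If $\sigma$ is a tuple of $S^*$, let $D_v(\sigma)$ be the distance in $T$ from $v$ to the set of medians of $\sigma$. We put
\begin{equation}\label{sum}
b_v(\sigma)=e^{-D_v(\sigma)/\rho},\qquad\text{so that}\qquad\sum_{i=1}^Nb_{v_i}(\sigma)=O(1).
\end{equation}

A tuple $\sigma$ of $S^*\setminus\{v_1,\dots,v_i\}$ is \emph{$i$-admissible} if $\gro xy{v_j}\geq\rho/5$ for all $j>i$ and all $x,y\in\sigma^*\setminus\{v_j\}$. The $0$-admissible tuples are short, and the subtuples of $S$ are $N$-admissible. Let $\sigma$ be $i$-admissible and $v=v_i$. If $v\notin\sigma^*$, then $\sigma$ is $(i-1)$-admissible. In the other case, Lemma~\ref{closure} and (\ref{bhk}) give the following fact, which justifies every evaluation of $c_{i-1}$ and $m_{i-1}$ below.
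\begin{quote}
If $v\in\sigma^*$ and $\tau\subset\sigma$ has $\theta_v$-diameter at most $4e^{-\kappa\rho/4}$, then $\tau$ and $(v,\tau)$ are $(i-1)$-admissible.
\end{quote}

We define $m_i$ and $c_i$ on $i$-admissible tuples by induction. Write $v=v_i$ and $\theta=\theta_v$. The \emph{threshold} is the random number $s=e^{-\kappa t}$, where $t$ is uniform in $[\rho/4,\rho/3]$. It is always independent of the other random choices. Its density is $O(e^{\kappa\rho/3}/\rho)$.

\paragraph{The centres.} Let $\tau$ be a triangle and $p$ a point. If $p\neq v$, an entry $x$ is \emph{far} when $\theta(p,x)>s$. If $p=v$, it is far when $\theta(x,y)>s$ for both other entries $y$. The \emph{outcome} of $\tau$ is
\begin{itemize}
\item $\tau$ itself, if no entry is far,
\item the triangle $\tau[x\to v]$, in which $v$ replaces $x$, if $x$ is the only far entry,
\item the symbol $\dagger$ otherwise. We let $m_{i-1}(\dagger)$ be the Dirac mass at $v$.
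\end{itemize}
If $v\notin\tau^*$ we put $m_i(\tau)=m_{i-1}(\tau)$, and call $\tau$ its only \emph{possible} outcome. Otherwise, consider the following Markov chain with at most five states. From the state $\tau'$, draw $p$ according to $m_{i-1}(\tau')$, draw $s$, and move to the resulting outcome of $\tau$. Let $\pi$ be the Ces\`aro limit of its distributions when it starts from $\dagger$. We put
\[
m_i(\tau)=\sum_{\tau'}\pi(\tau')\,m_{i-1}(\tau'),
\]
and call $\tau'$ possible if $\pi(\tau')>0$. Since $\pi$ is stationary, if $p$ has law $m_i(\tau)$ then the outcome $\tau'$ has law $\pi$. Thus
\begin{equation}\label{stationary}
m_i(\tau)=\mathbb E\,m_{i-1}(\tau'),\qquad\mathbb P(p=v)=\mathbb P(\tau'=\dagger).
\end{equation}

\begin{lemm}\label{position}
Let $\tau$ be an $i$-admissible triangle and $p\in\supp m_i(\tau)$.
\begin{enumerate}
\item[(i)] The point $p$ lies in the image of $X$ or in $\{v_1,\dots,v_i\}$, at distance $O(\rho)$ from the middle of $\tau$.
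\item[(ii)] Let $u=v_j\neq p$ with $j\geq i$. For any two entries $x,y\neq u$ of $\tau$,
\[
\theta_u(p,x)\leq C\max\{\theta_u(x,y),e^{-\kappa\rho/2}\}.
\]
\item[(iii)] If $\dagger$ is possible, the middle of $\tau$ is within $\rho/2$ of $v$. If $\tau[x\to v]$ is possible, then its median in $T$ is that of $\tau$, or else the two medians are $O(1)$-close and within $\rho/2$ of $v$.
\end{enumerate}
\end{lemm}

\begin{proof}
We argue by induction on $i$, making sure that the constants do not grow.

Assume first that (iii) holds at all levels up to $i$. We prove (i), and (ii) for $j>i$. A sequence of possible outcomes leads from $\tau$ to a triangle $\tau'$ such that either $p\in\supp m_0(\tau')$, or $p=v_l$ is within $\rho/2$ of the middle of $\tau'$ for some $l\leq i$. In both cases (\ref{E3}) holds for $\tau'$ and $u$. Since apices are $2\rho$ apart, the median moves at most once along the sequence. Let $\zeta,\zeta'$ be the middles of $\tau,\tau'$. If the median does not move, then $|\zeta-\zeta'|=O(1)$. If it does, then $\zeta$ and $\zeta'$ are within $\rho/2+O(1)$ of an apex other than $u$, so $\gro\zeta{\zeta'}u\geq\rho$. This gives (i), and (\ref{E3}) for $\tau$. Hence $\gro pxu\geq\min\{\gro xyu,\rho/2\}-O(1)$. So (ii) holds with a constant $C_1$ which does not involve the constant implicit in (iii).

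Assume now that (ii) holds with the constant $C_1$ at level $i-1$, for $u=v$. We prove (ii) for $j=i$, and (iii). We may suppose that $v\in\tau^*$. Suppose that the outcome $(v,y,z)$ of $\tau=(x,y,z)$ is produced by the point $v$, or by a point satisfying (ii) with a constant $C'\geq1$. Then
\begin{equation}\label{replace}
\theta(y,z)\leq2s,\qquad\theta(x,y)\geq s/C',\qquad\theta(x,z)\geq s/C'.
\end{equation}
The points of $\supp m_{i-1}(v,y,z)$ are at $\theta$-distance at most $2C_1s$ from $y$ and $z$. So they satisfy (ii) for $\tau$ with the constant $1+2C_1C'$. Every state that can be reached from $\dagger$ is reached in at most four steps, whence (ii).

If $\dagger$ is possible, the three sides of $\tau$ have $\theta$-length at least $s/C$. The three Gromov products at $v$ are then at most $\rho/3+O(1)$, which proves the first part of (iii). For the second part, let $\zeta$ and $\zeta'$ be the medians of $(x,y,z)$ and $(v,y,z)$ in $T$. If they differ, say $\zeta'\in(\zeta,z]$, then
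\[
|v-\zeta|=d(v,[x,y])=d(v,[y,z])+|\zeta-\zeta'|.
\]
By (\ref{replace}), $d(v,[x,y])\leq t+O(1)$ and $d(v,[y,z])\geq t-O(1)$. This gives the result.
\end{proof}

By (ii), if $v\notin\tau^*$ then the outcome is always $\tau$. So (\ref{stationary}) holds in this case too.

\paragraph{The cocycle.} Let $\phi$ be a face. Choose one of its triangles $\tau$ uniformly, then a point $p$ with law $m_i(\tau)$. If $p\neq v$, we say that $\phi$ is \emph{kept} when all its entries are at $\theta$-distance at most $s$ from $p$. If $p=v$, it is kept when its $\theta$-diameter is at most $s$. Let $\sigma$ be a simplex with faces $\phi_0,\dots,\phi_d$. If $v\notin\sigma^*$ we put $c_i(\sigma)=c_{i-1}(\sigma)$. Otherwise,
\begin{equation}\label{cocycle}
c_i(\sigma)=\mathbb E\,\Sigma,\qquad\text{where}\quad\Sigma=\sum_{\phi_j\text{ kept}}(-1)^jc_{i-1}(v,\phi_j).
\end{equation}
The joint law of the points used for the different faces is irrelevant, and we may choose it as we like. If all faces are kept, the cocycle relation gives $\Sigma=c_{i-1}(\sigma)$. If only the face opposite to $x$ is kept, then $\Sigma=c_{i-1}(\sigma[x\to v])$.

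The function $c_i$ is alternating, and it satisfies the cocycle relation on every $i$-admissible $(d+2)$-tuple $\xi$. This is clear if $v\notin\xi^*$. Otherwise (\ref{cocycle}) is valid for every simplex $\sigma\subset\xi$, because all faces are kept when $v\notin\sigma^*$. So on $\xi$ the function $c_i$ is the coboundary of $\phi\mapsto\mathbb P(\phi\text{ is kept})\,c_{i-1}(v,\phi)$.

\subsection{Estimation of the new cocycle}

In this subsection $w$ and $\ell$ are measured in $T$, which changes them by $O(1)$. We fix $R_0=C_0\rho$, where $C_0$ is a sufficiently large constant. Let $\sigma$ be an $i$-admissible tuple with $4$ or $d+1$ entries. We write $v=v_i$, $D=D_v(\sigma)$ and $b=b_v(\sigma)$. The points $p$ used for a triangle $\tau$ are always taken in $\supp m_i(\tau)$.

A \emph{successor} of $\sigma$ is an $(i-1)$-admissible tuple, equal to $\sigma$ or to some $\sigma[x\to v]$, whose triangles are possible outcomes of the corresponding triangles of $\sigma$. Iterating, we obtain the \emph{descendants} of $\sigma$. By Lemma~\ref{position}(iii), each median moves at most once along a line of descent. Consequently:
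\begin{quote}
($*$) On the descendants of $\sigma$, the quantities $w$, $\ell$ and $D_u$ differ by $O(1)$ from their values on $\sigma$.
\end{quote}
If $v\notin\sigma^*$, nothing changes at step $i$ and $\sigma$ is its own successor. In the one-step estimates below we therefore assume that $v\in\sigma^*$.

\begin{lemm}\label{classes}
There is a set $\mathcal E$ of thresholds, of probability $O(b^4/\rho)$, such that for $s\notin\mathcal E$ the relation $\theta(x,y)\leq s$ is an equivalence relation on the entries of $\sigma$. Moreover, whichever points $p$ are used,
\begin{enumerate}
\item[(i)] a face is kept if and only if it meets only one class,
\item[(ii)] a triangle $\tau$ has outcome $\tau$ if it meets one class, $\tau[x\to v]$ if it meets two classes and $x$ is its isolated entry, and $\dagger$ if it meets three classes.
\end{enumerate}
\end{lemm}

\begin{proof}
Suppose that $D\leq R_0$. Let $\mathcal E$ consist of the thresholds which are within a factor $4C$ of some $\theta(x,y)$, where $C$ comes from Lemma~\ref{position}(ii). It has probability $O(1/\rho)$. Outside $\mathcal E$, any two entries satisfy $\theta\leq s/4C$ or $\theta\geq4Cs$. If two entries of a triangle are equivalent and $p\neq v$, then $p$ is within $s/4$ of both. The assertions follow.

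Suppose that $D>R_0$. Let $e$ be the projection of $v$ on the hull of $\sigma$ in $T$. Either $|v-e|\geq D/2$, or $e$ is at distance at least $D/2$ from every median. In both cases the entries fall into at most two groups, in each of which the Gromov products at $v$ are at least $D/2-O(1)$. Each triangle has two entries in the same group, and we add the support of its measure to that group. By Lemma~\ref{position}(i) and the choice of $R_0$, the enlarged groups have $\theta$-diameter at most $\eta=e^{-\kappa D/4}$. It suffices to take for $\mathcal E$ the thresholds within $4\eta$ of some $\theta(x,y)$. This set has probability $O(\eta e^{\kappa\rho/3}/\rho)=O(b^4/\rho)$.
\end{proof}

Let $p,p'$ be points used for two triangles of $\sigma$, with $|p-p'|<1$. Either both equal $v$, or $|p-v|\geq\max\{\rho,D-O(\rho)\}$. In the second case $\theta(p,p')\leq e^{-\kappa(|p-v|-1)}|p-p'|$, so for every entry $x$,
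\begin{equation}\label{lipschitz}
\mathbb P\big(s\text{ lies between }\theta(p,x)\text{ and }\theta(p',x)\big)=O\big(b^4|p-p'|/\rho\big).
\end{equation}

\begin{lemm}\label{mismatch}
Let $x,x'$ be two entries of $\sigma$ with $\gro x{x'}v\geq r\geq\rho$. Let $\phi$ be a triangle or a face containing $x$ but not $x'$, and $\phi'=\phi[x\to x']$. Use for them the same threshold and random points $p,p'$ with $\mathbb E\min\{1,|p-p'|\}\leq\beta$. Then the results (outcomes, or being kept) correspond under $x\mapsto x'$, except with probability $O\big((b^4\beta+e^{-4r/\rho})/\rho\big)$.
\end{lemm}

\begin{proof}
We have $\theta(x,x')\leq Ce^{-\kappa r}<s$. So the results correspond when $s\notin\mathcal E$, which deals with the event $|p-p'|\geq1$. Suppose that $|p-p'|<1$. If the results differ, then $s$ lies between two corresponding distances used in the rules. These differ by at most $\theta(p,p')+\theta(x,x')$. We conclude as in (\ref{lipschitz}), using $e^{\kappa\rho/3-\kappa r}\leq e^{-4r/\rho}$.
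\end{proof}

\begin{prop}\label{holder}
If $\sigma=(x,x',y,z)$ is $i$-admissible, then
\[
W_i(\sigma):=W(m_i(x,y,z),m_i(x',y,z))\leq Ce^{-w(x,x';y,z)/\rho}.
\]
\end{prop}

\begin{proof}
Let $A$ be the best constant in this inequality, over all $i$ and $\sigma$. It is finite because $S^*$ is finite. We claim that if $w=w(x,x';y,z)\geq2R_0$, then
\begin{equation}\label{step}
W_i(\sigma)\leq\max_{\sigma'}W_{i-1}(\sigma')+O\Big(\frac{(A+1)\,b}\rho\,e^{-w/\rho}\Big),
\end{equation}
where $\sigma'$ ranges over the successors, and an empty maximum is zero.

Use for the two triangles a common threshold and an optimal coupling $(p,p')$. Call \emph{cost} the distance $W$ between the measures $m_{i-1}$ of the two outcomes. By (\ref{stationary}), $W_i(\sigma)$ is at most the expected cost. Let $e_1\in[x,x']$ and $e_2\in[y,z]$ be the two medians of $\sigma$.

\emph{First case: $|v-e_1|\leq|v-e_2|$.} Then $d(v,[y,z])\geq w/2$, so $y,z,p,p'$ are within $s$ of each other. Only $x$ and $x'$ can be far. Since $w(v,x';y,z)$ and $w(x,v;y,z)$ are at least $w-D$, the cost is always at most $Ab^{-1}e^{-w/\rho}$.

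\emph{Second case: $|v-e_2|<|v-e_1|$.} Then $\gro x{x'}v\geq\max\{w/2,D\}-O(1)$. By Lemma~\ref{mismatch}, the outcomes fail to correspond with probability $O((A+1)be^{-w/\rho}/\rho)$, and the cost is then at most $1$. When they correspond, they are equal, or both triangles are unchanged, or the same entry $y$ or $z$ is replaced by $v$ in both. The cost is again at most $Ab^{-1}e^{-w/\rho}$.

In both cases the contribution of $s\in\mathcal E$ is bounded by the error term of (\ref{step}). Suppose that $s\notin\mathcal E$. If a class has at least three entries, the cost is $W_{i-1}(\sigma')$ for a successor $\sigma'$, for almost every such $s$. Otherwise $\{y,z\}$ or $\{x,x'\}$ is a class. The two outcomes are then equal and the cost is zero. This proves (\ref{step}).

Now let $w\geq3R_0$. We iterate (\ref{step}) down to level $0$, using ($*$), (\ref{sum}) and (\ref{E1}). We get $W_i(\sigma)e^{w/\rho}\leq C+C(A+1)/\rho$. This also holds for $w<3R_0$, since $W\leq1$. Thus $A\leq C+C(A+1)/\rho$, and $A=O(1)$ for $\rho$ large.
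\end{proof}

\begin{prop}\label{decay}
If $\sigma$ is an $i$-admissible simplex, then $|c_i(\sigma)|\leq Ce^{-\ell(\sigma)/\rho}$.
\end{prop}

\begin{proof}
Let $A$ be the best constant. As in the previous proof, it is enough to show that if $\ell=\ell(\sigma)\geq2R_0$, then
\[
|c_i(\sigma)|\leq\max_{\sigma'}|c_{i-1}(\sigma')|+O\Big(\frac{(A+1)\,b}\rho\,e^{-\ell/\rho}\Big).
\]
For almost every $s\notin\mathcal E$, the sum $\Sigma$ in (\ref{cocycle}) is zero or equals $c_{i-1}(\sigma')$ for a successor $\sigma'$. It remains to bound the contribution of $\mathcal E$.

Let $\sigma_1\sqcup\sigma_2$ be a partition realizing $\ell$, and let $[e_1,e_2]$ be the segment of $T$ joining the two hulls. We may assume that $|v-e_1|\leq|v-e_2|$. The points $e_1,e_2$ are medians, and every median lies in one of the two hulls. Hence $v$ projects on $[e_1,e_2]$ within distance $D$ of $e_1$, and $v$ is at distance at least $\max\{\ell/2,D\}$ from the hull of $\sigma_2$. If a face $\phi$ contains at least two entries of $\sigma_2$, then $\ell(v,\phi)\geq\ell-D$. Its term in $\Sigma$ is therefore at most $Ab^{-1}e^{-\ell/\rho}$ in absolute value.

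This covers all faces unless $\sigma_2=\{y,y'\}$. In that case two faces remain, $\phi=\sigma_1\cup\{y\}$ and $\phi'=\sigma_1\cup\{y'\}$. If both are kept, then $\sigma$ has $\theta$-diameter at most $4s$. The cocycle relation on $(v,\sigma)$ expresses the sum of their two terms by means of $c_{i-1}(\sigma)$ and the terms of the other faces. This sum is thus $O(Ab^{-1}e^{-\ell/\rho})$. Finally, by Proposition~\ref{holder}, the points used for $\phi$ and $\phi'$ can be coupled with $\beta=Ce^{-\ell/\rho}$. By Lemma~\ref{mismatch}, the probability that exactly one of them is kept is $O(be^{-\ell/\rho}/\rho)$, and on this event $\Sigma=O(A)$. Since $\mathbb P(\mathcal E)=O(b^4/\rho)$, the inequality follows.
\end{proof}

The last estimate is the one in which no multiplicative loss is allowed. We write $\Sp_i$ for the spread associated with $m_i$.

\begin{prop}\label{margin}
If $\sigma$ is an $i$-admissible simplex, then $|c_i(\sigma)|+\frac14\Sp_i(\sigma)\leq1$.
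\end{prop}

\begin{proof}
Fix a triangle $\tau_0$ of $\sigma$. Choose for each triangle $\tau$ a point $p_\tau$ with law $m_i(\tau)$, in such a way that $\mathbb E\min\{1,|p_\tau-p_{\tau_0}|\}\leq\Sp_i(\sigma)$. Use these points and a common threshold for all triangles and faces. We split the probability space into disjoint events:
\begin{itemize}
\item no face is kept, with probability $P_0$;
\item for a successor $\sigma'$, some face is kept, the outcomes are the triangles of $\sigma'$ and $\Sigma=c_{i-1}(\sigma')$, with probability $P(\sigma')$;
\item the remaining event, which we call bad, with probability $Q$.
\end{itemize}

By Lemma~\ref{classes}, the bad event requires $s\in\mathcal E$, up to a null set. The probability that $|p_\tau-p_{\tau_0}|\geq1$ for some $\tau$ is $O(\Sp_i(\sigma))$. By (\ref{stationary}), the probability that some $p_\tau$ equals $v$ is $O(P_0+Q)$. Suppose that neither happens, and that all the points $p_\tau$ declare the same entries of $\sigma$ to be far. According as there are zero, one or several far entries, we obtain the successor $\sigma$, a successor $\sigma[x\to v]$, or no kept face. So the event is not bad. The probability that these points disagree is bounded by (\ref{lipschitz}). Altogether $Q\leq C\frac b\rho(\Sp_i(\sigma)+P_0+Q)$, and hence
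\[
Q\leq2C\,\frac b\rho\,\big(\Sp_i(\sigma)+P_0\big).
\]

By (\ref{stationary}) and Proposition~\ref{decay},
\[
\Sp_i(\sigma)\leq\sum_{\sigma'}P(\sigma')\Sp_{i-1}(\sigma')+P_0+Q,\qquad
|c_i(\sigma)|\leq\sum_{\sigma'}P(\sigma')|c_{i-1}(\sigma')|+CQ.
\]
Suppose that $|c_{i-1}|+\gamma\Sp_{i-1}\leq1$ on the successors, for some $\gamma\in[0,\frac12]$. Then
\[
|c_i(\sigma)|+\gamma\Sp_i(\sigma)\leq1-\tfrac12P_0+CQ\leq1+C'\,\frac b\rho\Sp_i(\sigma).
\]
So $\sigma$ satisfies the same inequality with $\gamma-C'b/\rho$ instead of $\gamma$. We apply this to the descendants of a given simplex, level by level, starting from $\gamma=\frac12$, which is given by (\ref{E2}). By ($*$) and (\ref{sum}), the total decrease of $\gamma$ is $O(1/\rho)$, which is less than $\frac14$.
\end{proof}

\subsection{An induction lemma}

\begin{lemm}[Induction lemma]\label{induction}
For every sufficiently large $\rho$ there exists $\Lambda\geq\rho$ such that the following holds for all $k$, as soon as $L$ is large enough. Let $(c,m)$ be a $\Lambda$-centred cocycle on a $2\rho$-dense orbit $\Omega$ of $X_k$. Then the image $\bar\Omega$ of $\Omega$ is $2\rho$-dense in $X_{k+1}$, and it carries a $\Lambda$-centred cocycle $(\bar c,\bar m)$ such that
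\begin{enumerate}
\item[(i)] $\bar m$ only depends on $m$, and for a given $m$ the cocycle $\bar c$ depends linearly on $c$,
\item[(ii)] if $\sigma$ has diameter at most $L$ in $X_k$, its image $\bar\sigma$ satisfies $\bar c(\bar\sigma)=c(\sigma)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Every point of $\bar X$ is within $\rho$ of the image of $X$, so $\bar\Omega$ is $2\rho$-dense. Let $\sigma$ be a triangle or a simplex of $\bar\Omega$, and $S$ a tuple containing it. In Section~\ref{sec:cross}, the computation of $m_N(\sigma)$ or $c_N(\sigma)$ only involves tuples of $\sigma^*$, and the apices outside $\sigma^*$ have no effect. The result thus only depends on the order induced on the apices of $\sigma^*$. We define $\bar m(\sigma)$ and $\bar c(\sigma)$ by averaging over all these orders. These maps are equivariant and invariant respectively.

A uniform order on the apices of $S^*$ induces a uniform order on those of $\sigma^*$. The cocycle relation and the conditions (C1)--(C4) each involve a single tuple $S$, and they are stable under averaging. By Lemma~\ref{position}(i) and Propositions~\ref{holder}, \ref{decay} and~\ref{margin}, the pair $(\bar c,\bar m)$ is a $C\rho$-centred cocycle. The constant $C\geq1$ does not depend on $\Lambda$. We may therefore take $\Lambda=C\rho$, and choose $L$ afterwards.

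Point (i) is clear from the construction. In the situation of (ii), $\sigma$ has diameter at most $1$ in $X$. Hence $\bar\sigma^*$ contains no apex, and $\sigma$ is the lift of $\bar\sigma$ by Theorem~\ref{sequence}(iii). So $\bar c(\bar\sigma)=c_0(\bar\sigma)=c(\sigma)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $G$, $H$, $\epsilon$ and $R$ be as in Theorem~\ref{main}. We fix $\rho$ and $\Lambda$ as in the induction lemma. For a triangle $\tau$ of $\HH^d$, let $m(\tau)$ be the average of the Dirac masses at its three internal points.

\begin{lemm}\label{base}
In $\HH^d$ we have $W(m(x,y,z),m(x',y,z))\leq Ce^{-w(x,x';y,z)}$, and a geodesic simplex $\sigma$ has volume at most $Ce^{-\ell(\sigma)/2}$.
\end{lemm}

\begin{proof}
We may assume that $w=w(x,x';y,z)$ is large. A geodesic at distance $r$ from a point is seen from that point under an angle $O(e^{-r})$. So the gradient of $p\mapsto|p-y|-|p-z|$ has norm $O(e^{-d(p,[y,z])})$. Integrating along $[x,x']$, we see that $\gro xzy$ and $\gro xyz$ change by $O(e^{-w})$ when $x$ is replaced by $x'$. The angle at $y$ between $[y,x]$ and $[y,x']$ is $O(e^{-\gro xzy-w})$. Hence the internal points on these two sides are $O(e^{-w})$-close. The same holds at $z$, which proves the first assertion.

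For the second one, take four entries of $\sigma$ with $w=w(x,x';y,z)\geq\ell(\sigma)$. In the Klein model centred at a point $q$, the edges $[x,x']$ and $[y,z]$ have Euclidean lengths $O(e^{-r})$ and $O(e^{-r'})$, where $r,r'$ are their distances to $q$. So $\sigma$ has Euclidean volume $O(e^{-r-r'})$. This also bounds the hyperbolic volume of its part in a ball of bounded radius around $q$. The simplex is covered by such balls, with centres spaced at unit distance along its edges. If $q_0$ is the middle of $(x,y,z)$, then $r+r'\geq\max\{w,|q-q_0|\}-O(1)$. Summing over the balls gives a volume $O((1+w)e^{-w})$.
\end{proof}

\paragraph{Initialization.} Let $X_0$ be $\HH^d$ with its metric multiplied by a small $a\leq1$. The orbit $\Omega_0=Go$ is then $2\rho$-dense. Let $f$ be $H$-invariant with $\|f\|_\infty\leq1$, and put
\[
c^{(0)}=\frac{\vol_f}{(1+\epsilon)V_d}.
\]
This is an alternating $H$-invariant cocycle on $\Omega_0$. By Lemma~\ref{base}, the pair $(c^{(0)},m)$ satisfies (C1), (C2) and (C3). There is a constant $\ell_0$ such that $|c^{(0)}|\leq\frac12$ on the simplices whose neck in $\HH^d$ exceeds $\ell_0$. On the other simplices, $|c^{(0)}|\leq1/(1+\epsilon)$ and the spread in $X_0$ is $O(a)$. Thus (C4) holds once $a$ is small enough, independently of $f$. We fix such an $a$, for which Theorem~\ref{sequence} also applies. We then take $n$ odd and so large that $L=L_n$ is at least $\max\{2,R\}$ and satisfies the requirements of the induction lemma.

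\paragraph{Induction.} Let $o_k$ be the image of $o$ in $X_k$. The induction lemma provides, for every $k$, a $\Lambda$-centred cocycle $(c^{(k)},m^{(k)})$ on $G_ko_k$. By (C4), $|c^{(k)}|\leq1$. The maps $m^{(k)}$ do not depend on $f$, so $c^{(k)}$ depends linearly on $f$.

\paragraph{End of the proof of the main theorem.} Let $g_0,\dots,g_d\in G$. The maps $X_k\to X_{k+1}$ are $1/L$-Lipschitz, so the diameter of $\{g_0o_k,\dots,g_do_k\}$ tends to zero. By Lemma~\ref{induction}(ii), the sequence
\[
(1+\epsilon)V_d\;c^{(k)}(g_0o_k,\dots,g_do_k)
\]
is eventually constant. Its limit is an $H$-invariant cocycle on $G^{d+1}$, bounded by $(1+\epsilon)V_d$. Two elements of $G$ which are equal modulo $H^n$ are equal in $G_k$ for all large $k$. The limit therefore descends to a cocycle $c_f$ on $(G/H^n)^{d+1}$. If $\{g_0o,\dots,g_do\}$ has diameter at most $R$ in $\HH^d$, the sequence is constant from $k=0$ on, with value $\vol_f(g_0,\dots,g_d)$. We finally extend $f\mapsto c_f$ to all bounded $H$-invariant functions by homogeneity. This proves Theorem~\ref{main}. \qed

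\end{document}
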